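# A complete classification of constant-factor approximable Min CSPs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Min CSP(Γ) has a constant-factor approximation algorithm whenever the core of Γ has a near-unanimity polymorphism and symmetric polymorphisms of all arities. For every other finite language, constant-factor approximation is NP-hard under the Unique Games Conjecture. This classifies all finite-valued CSPs and solves Dalmau and Krokhin's problem of characterizing robust satisfiability with linear loss.

## 1. Introduction

Let $\Gamma$ be a finite set of relations on a finite set $A$. An instance of Min CSP(Γ) is a weighted list of constraints from $\Gamma$. The goal is to minimize the weight of the violated constraints. Dalmau and Krokhin [DK] asked which of these problems have a constant-factor approximation, or equivalently a robust algorithm with linear loss. DeHaan, Huang and Lee [DHL] recently recorded the question as unresolved.

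A *polymorphism* is an operation on $A$ that preserves every relation of $\Gamma$. It is *symmetric* if it is invariant under permuting its arguments. It is *near-unanimity* (NU) if it has arity at least 3 and returns $a$ whenever all but at most one of its arguments equal $a$. The *core* of $\Gamma$ is its smallest retract. Passing to the core changes neither the optimum nor the value of the basic linear programming relaxation (BLP).

### Previous results

- The Boolean case is classified under the Unique Games Conjecture (UGC) [KSTW, DK].
- Beyond exactly solvable problems, constant factors were known for languages with distributive lattice polymorphisms [KOTYZ, DK]. Dalmau, Krokhin and Manokaran [DKM] extended this to the polymorphism $x\cap(y\cup z)$ and to one further language.
- For general NU languages, one can violate an $O(\varepsilon^{1/k})$ fraction of the weight when the optimum is $\varepsilon$, where $k$ depends on $\Gamma$ [DKKMMO].
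- For languages containing equality, a finite BLP integrality gap is necessary under the UGC [EVW]. This forces symmetric polymorphisms of all arities [KOTYZ]. An NU polymorphism of the core is also necessary unless P = NP [DKM].
- For languages containing equality, [DKM] restated finiteness of the gap as the existence of certain Lipschitz distributions on symmetric polymorphisms. They left open when these exist and how to sample them. They also conjectured that adding equality never affects constant-factor approximability. Under the UGC, adding equality is known to turn a loss $g(\varepsilon)$ into at most $O(g(\varepsilon^{1/6}))$ [BCGPŽ].

### New results

**Theorem 1.** Let $\Gamma$ be any finite constraint language.

**(a)** Suppose the core of $\Gamma$ has an NU polymorphism and symmetric polymorphisms of all arities. Then a randomized algorithm finds, in expected polynomial time, an assignment whose expected cost is at most $C_\Gamma$ times the BLP value.

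**(b)** Otherwise, assuming the UGC, Min CSP(Γ) is NP-hard to approximate within every constant factor.

Part (a) is unconditional, and part (b) does not assume equality. A nonnegative finite-valued cost function is within constant factors of the 0/1 function with the same zero set. So the theorem classifies all finite-valued CSPs as well.

The criterion is unchanged by adding equality, so the equality conjecture of [DKM] follows for randomized algorithms, assuming the UGC. The criterion is also decidable (Section 5.4).

### Method

We build on an idea that Kozik and Živný [KŽ] used for a different problem, minimum-cost CSPs with a conservative majority polymorphism. Each variable truncates its LP distribution at its own scale, determined by shared random thresholds. Small scales are reached with proportionally small probability. Variables are then fixed from coarse scales to fine ones.

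Their argument controls paths, which suffices for majority operations. General NU operations require trees, where truncation errors enter through side branches. We therefore use the coarse-to-fine argument only for variables that stay away from the thresholds (Section 4). The other variables are assigned recursively. An NU circuit combines the resulting assignments so that each variable depends on only boundedly many recursive calls (Section 5).

## 2. Preliminaries

In Sections 2–5, $\Gamma$ is a core with an NU polymorphism $f$ of arity $k+1$ and symmetric polymorphisms of all arities. Unary polymorphisms of a core are automorphisms, so the symmetric polymorphisms may be taken idempotent.

Regard $A$ and its powers as algebras whose operations are the idempotent polymorphisms. A *subuniverse* is a subset closed under these operations, and $\mathrm{Sg}(D)$ is the subuniverse generated by $D$. Singletons are subuniverses. For a binary relation $R$, write $S+R$ for the image of a set $S$.

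**Helly property** [BP]. A tuple belongs to a nonempty subuniverse $R$ of a product if each of its restrictions to at most $k$ coordinates belongs to the corresponding projection of $R$.

**Absorption.** For subuniverses $R\subseteq\bar R$, write $R\trianglelefteq\bar R$ ("$R$ absorbs $\bar R$") if $f(t_0,\dots,t_k)\in R$ whenever all $t_i$ lie in $\bar R$ and at most one lies outside $R$. A singleton absorbs every subuniverse containing it. If the relations in a primitive positive (pp) formula are replaced by absorbing subuniverses, the new relation defined absorbs the old one.

**Tree formulas.** Consider a CSP instance $J$ whose domains and relations are subuniverses. A *tree formula* of $J$ is a finite instance made of copies of its variables and constraints, whose incidence multigraph is a tree. Call $J$ *tree-satisfiable* if all its tree formulas are satisfiable.

In that case, let $B_v^*$ be the set of values that can be taken by every copy of $v$ in every tree formula. By gluing formulas at a copy of $v$, we see that $B_v^*$ is defined by a single tree formula, and so is nonempty. After all domains are restricted to the sets $B_v^*$, every constraint projects onto the domain of each of its positions.

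**Errors.** Given distributions $\lambda_1,\dots,\lambda_q$, the *error* of a $q$-ary relation $R$ is the minimum of $1-\pi(R)$ over their couplings $\pi$. For binary $R$, max-flow min-cut shows that the error equals
$$\max_S\big(\lambda_1(S)-\lambda_2(S+R)\big).\tag{1}$$

**The LP solution.** Let $X$ consist of the variables and the constraints of the input. Put $A_x=A$ for a variable $x$, and $A_\chi=A^r$ for a constraint $\chi=R_\chi(x_1,\dots,x_r)$. Let $d\ge2$ bound the sizes of these sets.

An optimal BLP solution consists of rational distributions $\lambda_x$ on $A_x$, for $x\in X$, such that the $j$th marginal of $\lambda_\chi$ is $\lambda_{x_j}$. Its value is $\sum_\chi w_\chi\lambda_\chi(A_\chi\setminus R_\chi)$. We call the numbers $\lambda_x(a)$ the *masses* of $x$. Let $\varepsilon_0$ be the least positive mass over all $x\in X$.

A *test* is a tuple $(x_1,\dots,x_q)\in X^q$ with $q\le k$, together with a subuniverse of $\prod_i A_{x_i}$. Repetitions are allowed. Its error is measured against $\lambda_{x_1},\dots,\lambda_{x_q}$.

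A partial assignment on $X$ is *$e$-robust* if it satisfies every test of error at most $e$ within its domain. A total $0$-robust assignment $H$ satisfies
$$H(\chi)=(H(x_1),\dots,H(x_r)),\tag{2}$$
since the graph of each coordinate projection is a test of error zero.

All constants below depend only on $\Gamma$.

## 3. Finding constant tuples

The first lemma is a version of Kozik's absorption argument [K]. We give a direct proof for the NU case.

**Lemma 2.** Let $\bar J$ be a finite instance in which every value of every domain $\bar B_v$ occurs in a solution. Obtain $J$ by replacing its domains and relations by absorbing subuniverses. If $J$ is tree-satisfiable, then $J$ is satisfiable.

*Proof.* Shrink the domains $B_v$ of $J$ to absorbing subuniverses of $\bar B_v$ that are minimal subject to tree-satisfiability. The tree formula defining $B_v^*$ defines $\bar B_v$ in $\bar J$. Hence $B_v^*\trianglelefteq\bar B_v$, and so $B_v^*=B_v$. If all domains are singletons, we are done. Suppose that $B=B_v$ has at least two elements.

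A *mixed formula* is a tree formula in which each relation and each domain comes from either $J$ or $\bar J$. Distinguish a root and some inputs, all of them copies of $v$ ranging over $B$. For nonempty proper subsets $C,C'\subset B$, write $C\to C'$ if, in some such formula, restricting the inputs to $C$ leaves exactly $C'$ as the set of root values.

This relation is reflexive, and it is transitive by substitution. Starting from a singleton, pass to a terminal equivalence class $\mathcal K$. All its members absorb $\bar B_v$. Choose $U\in\mathcal K$ maximal under inclusion.

*Observation.* If $C,C'\in\mathcal K$, there are binary relations $S\trianglelefteq\bar S$ such that
$$S\subseteq B^2,\qquad B+S=B,\qquad C'\subseteq C+S\in\mathcal K,$$
and $\bar S$ is reflexive on $\bar B_v$ and defined by a tree formula of $\bar J$.

To see this, take a formula for $C\to C'$ and restrict its inputs one at a time. Initially the root set is $B$. Consider the first input whose restriction makes the root set proper. Let $S$ be the relation between this input and the root just before that restriction. Let $\bar S$ be the corresponding unrestricted relation in $\bar J$. It is reflexive because solutions of $\bar J$ lift to tree formulas.

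*Claim.* Every $C\in\mathcal K$ is contained in $U$.

Apply the observation to $U,C$ to get $S_1$, and then to $U+S_1,U$ to get $S_2$. By maximality, $U+S_1+S_2=U$. Let $P$ be a power of the composition $S_1S_2$ with $PP=P$, and let $\bar P$ be the same power of $\bar S_1\bar S_2$. Then $U+P=U$ and $B+P=B$. By reflexivity, the set $W=B\cap(U+\bar P)$ contains $U\cup C$.

It suffices to show that $W\ne B$. Indeed, then $U\to W$, so $W=U$ by maximality.

Every element of $B\setminus U$ has a $P$-predecessor in $B\setminus U$. Since $P$ is transitive, there is $o\in B\setminus U$ with $(o,o)\in P$. Suppose $o\in W$. Walking backwards inside $U$ in the same way gives $u\in U$ with $(u,u)\in P$ and $(u,o)\in\bar P\bar P$.

Let $z_i=f(o,\dots,o,u,\dots,u)$, with $i$ copies of $o$. Since $P=PP\trianglelefteq\bar P\bar P$, we have $(z_i,z_{i+1})\in P$ for $0\le i\le k$. As $z_0=u\in U$, we get $o=z_{k+1}\in U$. This contradiction proves the claim.

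Finally, take any tree formula of $J$ and restrict its copies of $v$ to $U$, one at a time. At a first failure, the values available for the current copy would form a nonempty set $C$ disjoint from $U$, with $U\to C$. The claim excludes this. So $B_v$ can be replaced by $U$, contrary to minimality. ∎

The next lemma is the only place where symmetric polymorphisms are used.

**Lemma 3.** There is a constant $c_0>0$ with the following property. Let $\lambda$ be a distribution on $A_x$, let $\emptyset\ne D\subseteq A_x$, and suppose $\mu=\min_{a\in D}\lambda(a)>0$. Consider a nonempty family of subuniverses
$$T_i\trianglelefteq\bar T_i\subseteq\mathrm{Sg}(D)^{q_i},\qquad 1\le q_i\le k.$$
Suppose that each $\bar T_i$ has error at most $c_0\mu$ against $(\lambda,\dots,\lambda)$. Suppose also that all unary projections of all $T_i$ equal the same nonempty set $B$. Then some $b\in B$ satisfies $(b,\dots,b)\in T_i$ for every $i$.

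*Proof.* Consider the homogeneous linear system asking for nonnegative measures $\lambda'$ on $A_x$ and $\pi_i$ on $\bar T_i$, such that every marginal of every $\pi_i$ equals $\lambda'$. Our couplings, restricted to the $\bar T_i$, satisfy it up to $c_0\mu$ with $\lambda'=\lambda$.

By Hoffman's bound [H], the distance to the solution set of a feasible linear system is at most a constant times the violation. Only finitely many systems occur here. So if $c_0$ is small enough, there is an exact solution with $\lambda'$ positive on $D$. We may take it rational and scale it to be integral.

Thus $\lambda'$ is a multiset, of size $N$ say, containing every element of $D$. Each $\bar T_i$ contains a list of $N$ tuples whose columns are all arrangements of this multiset.

Let $\bar J$ have these arrangements as variables, each with domain $\mathrm{Sg}(D)$. Impose $\bar T_i(w_1,\dots,w_{q_i})$ whenever it holds at all $N$ positions. Evaluation at any position is a solution. The solutions form a subuniverse, so every value of every domain occurs in one.

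Replace $\bar T_i$ by $T_i$, and replace the domains by $B$. Projecting shows that $B\trianglelefteq\mathrm{Sg}(D)$. The new instance is tree-satisfiable because its constraints project onto their domains. By Lemma 2 it has a solution $h$.

Take the columns $w_1,\dots,w_{q_i}$ of the list for $\bar T_i$. For each permutation $\tau$ of the $N$ positions,
$$\big(h(w_1^\tau),\dots,h(w_{q_i}^\tau)\big)\in T_i.$$
As $\tau$ varies, each $w_j^\tau$ runs through all arrangements equally often. Applying a fixed idempotent symmetric polymorphism of arity $N!$ therefore gives a constant tuple in $T_i$, whose value does not depend on $i$. ∎

## 4. Fixing variables from coarse scales to fine scales

Put $\delta=1/(8(1+kd))$. A constant $0<c\le1/d$ is chosen in the proof below. Fix $0<e\le1$ and $0<\eta\le ce$. For $x\in X$ and $0<\rho\le\eta$, define:

- $D_x(\rho)=\{a:\lambda_x(a)\ge\rho\}$, which is nonempty;
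- $\eta_x(\rho)$, the largest number $\eta2^{-j}$, with $j\in\{0,1,\dots\}$, that is at most $c\min_{a\in D_x(\rho)}\lambda_x(a)$;
- $Z_x(\rho)=\{\lambda_x(S):S\subseteq A_x\}+\eta_x(\rho)\mathbb Z$.

For $\theta\in[0,1]$, call $x$ *regular at $(\rho,\theta)$* if it has no mass in $[\delta\rho,\rho)$ and $\operatorname{dist}(\theta,Z_x(\rho))\ge\rho/4$. This forces $\eta_x(\rho)\ge\rho/2$.

Write $\lfloor z\rfloor_\gamma=\gamma\lfloor z/\gamma\rfloor$. The *type* of a regular $x$ is $v=(x,D_v,\varphi_v)$, where
$$D_v=D_x(\rho),\qquad \varphi_v(S)=\lfloor\lambda_x(S)-\theta\rfloor_{\eta_x(\rho)}\quad(S\subseteq D_v).$$
The type determines $\lambda_v:=\lambda_x$ and $\eta_v:=\eta_x(\rho)$. There are finitely many types. Two regular pairs $(\rho,\theta)$ give $x$ the same type if they give the same set $D_x$ and their shifts lie in the same component of $\mathbb R\setminus Z_x$.

**Lemma 4 (Extension).** Let $s$ be $e$-robust with domain $W$. One can assign a value $\sigma(v)\in\mathrm{Sg}(D_v)$ to each type of each $x\notin W$ so that the following holds for all $\rho\le\eta$ and $\theta\in[0,1]$. Extend $s$ by giving each regular $x\notin W$ the value of its type. The resulting partial assignment $s_{\rho,\theta}$ is $\delta\rho$-robust.

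*Proof.* For each $(\rho,\theta)$, take all tests of error at most $\delta\rho$ whose members lie in $W$ or are regular. Replace the members outside $W$ by their types. This gives finitely many constraints, and we must satisfy them all.

We assign the types in order of nonincreasing $\eta_v$. At any stage, the members of $W$ and the assigned types are *pinned*, and the other types are *free*. Define two instances on the free types, with domains $\mathrm{Sg}(D_v)$:

- in $J$, pinned positions carry their assigned values;
- in $\bar J$, each pinned position is unrestricted and separately existentially quantified.

The relations of $J$ absorb those of $\bar J$. In tree formulas we view pinned positions as leaves.

Let $\gamma$ be any number $\eta2^{-j}$ with $\gamma\ge\eta_v$ for all free $v$. Consider a constraint that arises at $(\rho,\theta)$ and has a free position. It has a coupling under which, except with probability
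$$(1+kd)\delta\rho=\rho/8\le\gamma,\tag{3}$$
the tuple is allowed and every free position of type $v$ lies in $D_v$. We derive three facts about $\bar J$.

**(F1)** *Each constraint projects onto the domain of each free position.* Every mass in $D_v$ exceeds $\rho/8$. So the projection contains $D_v$, and hence $\mathrm{Sg}(D_v)$.

**(F2)** *The relation defined by a path between two free types has error at most $3\gamma$, whatever its length.*

Consider one step from $v$ to $w$, through a constraint arising at $(\rho,\theta)$. Let $S\subseteq D_v$, and let $S'$ be its image intersected with $D_w$. By (3), $\lambda_w(S')\ge\lambda_v(S)-\rho/8$. By regularity, $\lambda_v(S)-\theta$ has distance at least $\rho/4$ from $\gamma\mathbb Z$. Therefore
$$\lfloor\varphi_w(S')\rfloor_\gamma\ge\lfloor\varphi_v(S)\rfloor_\gamma.$$

Iterate this along a path with relation $P$, whose end types $v,w$ arise at shifts $\theta_v,\theta_w$. Taking $S=\emptyset$ in both directions gives $|\theta_v-\theta_w|<\gamma$. Hence $\lambda_v(S)\le\lambda_w(S+P)+2\gamma$ for all $S\subseteq D_v$. The mass outside $D_v$ is at most $\gamma$, so (1) gives (F2).

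**(F3)** *The projection of a tree formula onto at most $k$ marked vertices, free or pinned, has error at most $C_1\gamma$, where $C_1$ depends only on $k$.*

Take the smallest subtree containing the marked vertices and the constraints of the marked pinned positions. Call a constraint a *junction* if it has degree at least 3 in this subtree or has a marked pinned position. Call a variable vertex of the subtree a *terminal* if it is marked, has degree at least 3 there, or is adjacent to a junction.

The terminals cut the subtree into $O(k)$ pieces. Each piece is either a junction with its neighbours or a path between two free terminals. By (3) and (F2), the terminals of each piece have a coupling that extends to a solution of the piece except with probability $3\gamma$.

These couplings agree on shared terminals, so they can be glued along the tree. By (F1), a solution of the subtree's constraints extends to the whole formula. A union bound gives (F3).

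Choose $c$ so that $C_1c\le\min(1,c_0)$. We maintain the invariant that $J$ is tree-satisfiable and that every constraint without a free position is satisfied.

*Initially,* constraints without a free position hold because $\delta\rho\le e$. Take a tree formula. Its $\bar J$-version is satisfiable by (F1). By (F3) with $\gamma=\eta$, its projection onto any $k$ or fewer pinned positions is a test of error at most $e$, which $s$ satisfies. By the Helly property, all pinned values can be imposed at once.

*For the inductive step,* let $v$ be the next type and put $\gamma=\eta_v$. Restrict $J$ to its domains $B_w^*$. By (F1), these absorb $\mathrm{Sg}(D_w)$.

For each tree formula with between one and $k$ marked copies of $v$, let $T$ and $\bar T$ be its projections onto those copies in $J$ and in $\bar J$. Then $T\trianglelefteq\bar T$, and every unary projection of $T$ is $B_v^*$. By (F3), the error of $\bar T$ is at most $C_1\eta_v\le c_0\min_{a\in D_v}\lambda_v(a)$.

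Lemma 3 gives $b\in B_v^*$ whose constant tuples lie in every such $T$. By the Helly property, every tree formula has a solution in which all copies of $v$ equal $b$. So setting $\sigma(v)=b$ preserves the invariant. ∎

For a generic $\theta$ and sufficiently small $\rho$, every $x$ is regular. Thus every $e$-robust partial assignment has a total $0$-robust extension.

## 5. The rounding

### 5.1 The circuit

**Lemma 5.** There are terms $t(y_1,\dots,y_m)$ and $u_1,\dots,u_m$ built from $f$ such that, for each $i$,
$$u_i(x,y,x)=x,\qquad u_i(x,u_i(x,y,z),z)=u_i(x,y,z),$$
$$t(x,\dots,x,y,z,\dots,z)=t(x,\dots,x,u_i(x,y,z),z,\dots,z),$$
where the middle argument of $t$ is in position $i$.

*Proof.* The ternary term operations of $f$ form a finite monoid under $(p\cdot q)(x,y,z)=p(x,q(x,y,z),z)$. For $0\le j\le k$, let $f_j=f(x,\dots,x,y,z,\dots,z)$, with $j$ copies of $x$.

Label the node $j_1\dots j_n$ of the infinite $(k+1)$-ary tree by $f_{j_1}\cdots f_{j_n}$. Cut each branch at the first node whose label repeats that of an ancestor. The resulting finite tree, with $f$ at its internal nodes, is $t$.

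The label of leaf $i$ is $p_i=t(x,\dots,x,y,z,\dots,z)$. By construction, $p_i=p_i\cdot w$ for some nonempty product $w$ of the $f_j$. Every such product satisfies $w(x,y,x)=x$. Let $u_i$ be a power of $w$ with $u_i\cdot u_i=u_i$. ∎

Put $\Lambda=100m4^{k+1}/\delta$. A constant $\kappa>0$ with $\Lambda\kappa\le c/8$ is fixed in the proof of Lemma 9.

We now define a random total $0$-robust extension $\mathrm{Round}(s,e)$ of any $e$-robust assignment $s$. It serves only to prove that a solution exists, and the algorithm will not compute it.

Let $h_*$ be any total $0$-robust extension of $s$. If $e<\varepsilon_0$, return $h_*$. Otherwise:

1. Choose $1/\eta$ uniformly in $[1/(ce),2/(ce)]$, and then $\theta$ uniformly in $[0,\eta)$. Apply Lemma 4.
2. Put $\rho_n=\kappa e4^{-n}$, $e_n=\rho_n/\Lambda$, and $\theta_i=\theta+4i\rho_0$. Take the least $N\ge k+1$ with $\rho_{N-k-1}\le\varepsilon_0$.
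3. For $1\le i\le m$ and $0\le n\le N$, use fresh randomness to form the *samples*
$$h^\pm_{i,n}=\mathrm{Round}(s_{\rho_n,\,\theta_i\pm\rho_n},\,e_n).$$
4. Write $U_{i,n}(y)=u_i(h^-_{i,n},y,h^+_{i,n})$. Set $y_{i,n}=h_*$ for $n>N$. For $n=N,\dots,0$, set
$$y_{i,n}=f\big(U_{i,n}(y_{i,n+1}),\dots,U_{i,n}(y_{i,n+k+1})\big).$$
5. Return
$$H=f\big(t(y_{1,0},\dots,y_{m,0}),\dots,t(y_{1,k},\dots,y_{m,k})\big).$$

Operations act pointwise on assignments. The recursive calls are valid because $e_n\le\delta\rho_n$. Since $H$ is an idempotent polymorphism applied to total $0$-robust extensions of $s$, it is itself such an extension.

### 5.2 Which samples matter

Fix $x$ outside the domain of $s$. Call a sample *regular* if $x$ is regular at the corresponding pair $(\rho_n,\theta_i\pm\rho_n)$. Its value at $x$ is then the value of its type.

Call an index $j$ *clear* if $x$ has no mass in $[\delta\rho_{j+k},\rho_j]$. Call it *calm for $i$* if, in addition, $\operatorname{dist}(\theta_i,Z_x(\rho_j))\ge2\rho_j$.

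If $j$ is calm for $i$, all samples $h^\pm_{i,n}$ with $j\le n\le j+k$ are regular and have the same type. By the first identity of Lemma 5, the values $y_{i,j}(x),\dots,y_{i,j+k}(x)$ all equal the value of that type. Hence $H(x)$ does not depend on any deeper input for this $i$.

Accordingly, call $(i,n)$ and its two samples *live* if no $j<n-k$ is calm for $i$. The next lemma is our analogue of the tail bound in [KŽ].

**Lemma 6.** For every $\eta$, we have $\Pr_\theta[(i,n)\text{ is live}]\le C_2\rho_n/e$, where $C_2$ may depend on $\kappa$.

*Proof.* Let $\Theta_n$ be the set of values of $\theta_i$ for which no $j<n$ is calm. We show that $\Theta_n$ is covered by $O(1)$ intervals of length $\rho_n$. For $n=0$, $O(1/\kappa)$ intervals suffice.

Only $O(1)$ indices are not clear, and each multiplies the number of intervals by at most four.

The clear indices form $O(1)$ runs. In a run starting at $j_0$, the set $Z_x(\rho_j)$ is constant. It has period at least $c\rho_{j_0}/2$ and at most $2^d$ points per period. So an interval of length $\rho_{j_0}$ is within distance $2\rho_{j_0}$ of only $O(1)$ of these points. For every $j$ in the run, the intersection of that interval with $\Theta_{j+1}$ is therefore covered by $O(1)$ intervals of length $\rho_{j+1}$. Thus a whole run costs only a constant factor.

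For $n>k$, liveness means $\theta_i\in\Theta_{n-k}$, and $\theta_i$ is uniform on an interval of length at least $ce/2$. For $n\le k$, take $C_2\ge4^k/\kappa$. ∎

Call $n$ *special* if the distance between some two points of $Z_x(\rho_n)$ lies in $[\rho_n/\Lambda,\Lambda\rho_n]$. This depends on $\eta$ but not on $\theta$.

**Lemma 7.** At most $M$ indices are special, where $M$ is a constant independent of $\kappa$.

*Proof.* The set $Z_x(\rho_n)$ takes at most $d$ values. Fix one, with period $\gamma$. The corresponding indices satisfy $\rho_n\le2\gamma/c$, so boundedly many of them have $\Lambda\rho_n\ge\gamma/2$. There are at most $4^d$ distances below $\gamma/2$ between points of this set. Each makes $O(\log\Lambda)$ indices special. ∎

**Lemma 8 (Erasure).** Suppose $n\le N-k-1$ is not special and a sample $h^\pm_{i,n}$ is irregular. As long as the regular samples keep their values, $H(x)$ does not depend on the value of this sample.

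*Proof.* Every mass of $x$ is a distance between points of $Z=Z_x(\rho_n)$. So $x$ has no mass in $[\rho_n/\Lambda,\Lambda\rho_n]$. For $|n'-n|\le k+1$, the sets $D_x$ and $Z_x$ at $\rho_{n'}$ are therefore the same as at $\rho_n$, and the mass condition for regularity holds.

Irregularity thus gives $z\in Z$ within $\rho_n/4$ of $\theta_i\pm\rho_n$. Every point of $Z$ within $\Lambda\rho_n$ of $z$ lies in
$$I=(z-\rho_n/\Lambda,\;z+\rho_n/\Lambda).$$
The interval $I$ lies on one side of $\theta_i$, at distances between $0.7\rho_n$ and $1.3\rho_n$ from it.

Consequently, all other samples $h^\pm_{i,n'}$ with $|n'-n|\le k+1$ are regular. If $n\le k$, so are all samples $h^\pm_{i',n'}$ with $i'\ne i$ and $n'\le k$. Among all these samples, those whose shift is left of $I$ have a common value $p$ at $x$. Those whose shift is right of $I$ have a common value $q$. We now evaluate the circuit at $x$.

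For $n<n'\le n+k+1$, both shifts lie on the same side of $I$ as $\theta_i$. Hence $y_{i,n'}=b$ for a fixed $b\in\{p,q\}$.

For $\max(0,n-k-1)\le n'<n$, the map $U_{i,n'}$ is $U=u_i(p,\cdot,q)$, and $U(U(b))=U(b)$. By descending induction, $y_{i,n'}=U(b)$. Indeed, every argument of $f$ in its definition equals $U(b)$, except possibly $U(y_{i,n})$.

If $n>k$, the sample affects $H(x)$ only through $y_{i,n-k-1},\dots,y_{i,n-1}$, so we are done.

If $n\le k$, take any $n'\le k$ with $n'\ne n$. Then $y_{i,n'}\in\{b,U(b)\}$. Also $y_{i',n'}$ equals $p$ for $i'<i$ and $q$ for $i'>i$. By Lemma 5, all but at most one of the arguments of the final $f$ equal $t(p,\dots,p,b,q,\dots,q)$. This value is therefore $H(x)$. ∎

### 5.3 The probability of failure

Fix a subuniverse $B\subseteq A_x$, and put $\varepsilon=\lambda_x(A_x\setminus B)$. If $\varepsilon=0$, then $H(x)\in B$ by $0$-robustness, and we say that $x$ is never lost.

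Otherwise $\varepsilon\ge\varepsilon_0$. Say that a call *loses* $x$ if one of the following holds:

- **(L1)** $e\le\varepsilon$;
- **(L2)** some live $(i,n)$ has $\rho_n\le\varepsilon$;
- **(L3)** for some live irregular sample with a special index, the recursive call loses $x$.

This event depends only on $\lambda_x$, $\varepsilon$, $e$ and the random numbers. It does not depend on the assignments.

**Lemma 9.** If $x$ is not lost, then $H(x)\in B$. For suitable $\kappa$, the probability of losing $x$ is $O(\varepsilon/e)$. Moreover, deciding whether $x$ is lost requires inspecting $O(1)$ calls in expectation.

*Proof.* Suppose $x$ is not lost. Every live $(i,n)$ has $\rho_n>\varepsilon$, so $n<N-k-1$ and $D_x(\rho_n)\subseteq B$. Hence live regular samples have values in $B$. Live irregular samples with special indices have values in $B$ by induction on the recursion.

By Lemma 8, the values of the other live samples can be replaced, one at a time, by elements of $B$ without changing $H(x)$. The remaining inputs are irrelevant. Hence $H(x)\in B$.

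For the probability, let the *rank* of $e$ be the number of pairs $S,S'\subseteq A_x$ with $0<\lambda_x(S)-\lambda_x(S')<e$. The rank is at most $4^d$. Define
$$L_{-1}=0,\qquad L_j=2\big(1+mC_2+2mM\Lambda C_2L_{j-1}\big).$$
We prove, by induction on the recursion, that the loss probability at rank $j$ is at most $L_j\varepsilon/e$.

This is clear under (L1). By Lemma 6, applied to the least $n$ with $\rho_n\le\varepsilon$, the event (L2) has probability at most $mC_2\varepsilon/e$. For (L3), we distinguish two kinds of index.

*Indices for which $e_n$ has smaller rank.* Condition on $\eta$. At most $2mM$ samples have special indices. The recursive calls use fresh randomness, so by Lemma 6 each sample contributes at most
$$\frac{C_2\rho_n}{e}\cdot\frac{L_{j-1}\varepsilon}{e_n}=\Lambda C_2L_{j-1}\frac\varepsilon e.$$
Together with (L2), these contribute at most $\tfrac12L_j\varepsilon/e$.

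*Indices for which $e_n$ has the same rank.* Here no difference $\Delta=\lambda_x(S)-\lambda_x(S')$ has absolute value in $[e_n,e)$. In particular, no mass lies in this interval. So $\eta_x(\rho_n)=\eta$, and the mass condition for regularity holds. Given $\eta$, a sample is therefore irregular with probability at most
$$2^d\rho_n/(2\eta)\le2^d\rho_n/(ce).$$

If such an $n$ is special, then $|\Delta-\ell\eta|\in[e_n,\Lambda\rho_n]\subset[e_n,e)$ for some difference $\Delta$ and some integer $\ell$. Necessarily $\ell\ne0$. Call $\eta$ *resonant* if some $\Delta/\eta$ is within $2\Lambda\kappa/c\le1/4$ of a nonzero integer. We have shown that special indices of this kind exist only when $\eta$ is resonant.

For fixed $\Delta\neq 0$, the number $|\Delta|/\eta$ is uniform on an interval $[u,2u]$. Resonance requires $u\ge3/8$, and the interval meets the neighbourhoods of at most $u+2$ integers. Thus $\Pr[\text{resonant}]=O(\kappa)$, with an implied constant independent of $\kappa$.

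The total contribution of these indices is at most
$$\Pr[\text{resonant}]\cdot2mM\cdot\frac{2^d\Lambda}{c}\cdot L_j\frac\varepsilon e.$$
None of $m,M,\Lambda,c$ depends on $\kappa$. Fix $\kappa$ so that this is at most $\tfrac12L_j\varepsilon/e$. The probability bound follows.

Finally, deciding whether $x$ is lost requires following only special indices. So a call has at most $2mM$ inspected children of smaller rank. By the choice of $\kappa$, it has at most $1/2$ inspected children of the same rank in expectation. The same induction bounds the expected number of inspected calls by $E_j$, where $E_{-1}=0$ and $E_j=2(1+2mME_{j-1})$. ∎

### 5.4 Proof of Theorem 1(a)

The algorithm is as follows.

1. Solve the BLP.
2. For each constraint $\chi$, decide whether $\mathrm{Round}(\emptyset,1)$ loses $\chi$, with $B=R_\chi$. Generate the random numbers of a call when it is first inspected, and reuse them for all constraints.
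3. Delete the lost constraints and solve the remaining CSP instance.

By Lemma 9 and (2), the remaining instance is satisfiable. A solution can be found in polynomial time because $\Gamma$ has an NU polymorphism [FV]. The expected deleted weight is
$$O\Big(\sum_\chi w_\chi\lambda_\chi(A_\chi\setminus R_\chi)\Big)=O(\mathrm{BLP}).$$
Each constraint inspects $O(1)$ calls in expectation, and each inspection examines $O(1+\log(1/\varepsilon_0))$ indices.

Polynomially many random bits per call suffice. Every estimate above covers an event by intervals of length $\Omega(\varepsilon_0)$ for $\theta$, or $\Omega(1)$ for $1/\eta$. Sampling on a sufficiently fine rational grid changes these estimates by at most an absolute constant factor, which is absorbed in $\kappa$ and $C_2$. ∎

**Decidability.** Given $k$ and $d$, Lemma 3 involves finitely many linear systems. A maximum-support integral solution of each is computable. So the proof uses symmetric polymorphisms of only a computable finite set of arities.

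If these exist, every instance with BLP value zero is satisfiable, and then symmetric polymorphisms of all arities exist [KOTYZ]. The existence of an NU polymorphism is decidable [B]. Hence so is the criterion in Theorem 1.

## 6. Hardness without equality

Let $\Gamma$ be a core that fails the criterion. We continue to regard $A$ as the algebra of its idempotent polymorphisms.

### 6.1 Constants and gadgets

We may add all singleton unary relations to $\Gamma$. To simulate them, introduce variables $c_a$ for $a\in A$. Impose $R(c_{a_1},\dots,c_{a_r})$, with prohibitively large weight, for every tuple of every $R\in\Gamma$. These constraints force an automorphism, so we may normalize to $c_a=a$.

Replace a constraint $x=a$ by the same list of constraints, with $x$ in place of $c_a$, each carrying the weight of $x=a$. The list is satisfied exactly when $x=a$, since otherwise it would describe a noninjective endomorphism. The optimum changes by at most a constant factor.

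Every subuniverse of a power of $A$ is now pp-definable from $\Gamma$ and equality [G]. Equalities in a definition can be eliminated by identifying variables. This merges two free variables only if their coordinates agree throughout the relation.

### 6.2 No NU polymorphism

This case adapts the reduction in [DKM]. If CSP(Γ) does not have bounded width, it has no robust algorithm unless P = NP, and the optimum is NP-hard to approximate within any constant [DK].

Otherwise, $A$ generates a congruence meet-semidistributive variety [LZ]. A cube term would make this variety congruence modular, and hence distributive. A cube term together with distributivity yields an NU term [BIMMVW]. So $A$ has no cube term.

By [MMM], there are then subuniverses $\emptyset\ne C\subsetneq D$ such that
$$R_q=D^q\setminus(D\setminus C)^q$$
is a subuniverse for every $q$. No two coordinates of $R_q$ agree identically, so it has a pp-definition without equality.

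Fix $a\in D\setminus C$. Given a $q$-uniform hypergraph, place a prohibitively heavy gadget for $R_q$ on each edge, and a unit-weight constraint $x_v=a$ on each vertex. The optimum is the size of a minimum vertex cover. For $q\ge3$, this is NP-hard to approximate within any factor below $q-1$ [DGKR]. Since $q$ is arbitrary, this case is proved.

### 6.3 An NU polymorphism, but no symmetric polymorphism of arity $n$

The following lemma uses standard domination and centre arguments from clone theory.

**Lemma 10.** Let $K$ be a finite idempotent algebra with an NU term. Let $G$ be a group of automorphisms of $K$ with no proper nonempty invariant subuniverse. Let $R\subseteq K^q$ be a $G$-invariant subuniverse that is closed under permuting coordinates. Then $R=K^q$ in each of these cases:

1. $q\ge3$ and $R$ contains every tuple with a repeated entry;
2. $q=2$ and $R$ is reflexive and connected.

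*Proof.* (1) Choose a minimal nonempty $G$-invariant set $Q\subseteq K$ such that $R\cap Q^q$ is preserved by some NU operation $f'$ on $Q$. For $u,v\in Q$, write $u\preceq v$ if $(u,\mathbf t)\in R$ implies $(v,\mathbf t)\in R$ for all $\mathbf t\in Q^{q-1}$.

The maximal elements of this preorder form a $G$-invariant set. Fix each of them, and send every other element to a maximal element above it. This map preserves $R\cap Q^q$. Composing it with $f'$ gives a suitable NU operation on the maximal elements. By minimality, every element of $Q$ is maximal, so $\preceq$ is an equivalence relation $\sim$.

Let $P(j)$ be the statement that $f'(\mathbf z)\sim v$ whenever all but at most $j$ entries of $\mathbf z$ equal $v$. Then $P(1)$ holds. We show that $P(j)$ implies $P(2j)$.

Split the exceptional positions of $\mathbf z$ into sets $I_1,I_2$, each of size at most $j$. Take any $(v,t_1,\dots,t_{q-1})\in R\cap Q^q$. For each position $i$, form the tuple $(z_i,t_1,\dots,t_{q-1})$, replacing $t_\ell$ by $z_i$ if $i\in I_\ell$. All these tuples lie in $R$. Applying $f'$ gives
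$$(f'(\mathbf z),t_1',t_2',t_3,\dots,t_{q-1})\in R,$$
where $t_\ell'\sim t_\ell$ by $P(j)$. Hence $v\preceq f'(\mathbf z)$, which proves $P(2j)$.

Thus $P(j)$ holds for all $j$, and all elements of $Q$ are equivalent. Changing a constant tuple one entry at a time gives $Q^q\subseteq R$. By idempotence, $\mathrm{Sg}(Q)^q\subseteq R$. Finally, $\mathrm{Sg}(Q)$ is $G$-invariant, so it equals $K$.

(2) Suppose $R\ne K^2$. By repeated squaring, we may assume that $R\ne K^2$ and $RR=K^2$. Let $R^{(j)}$ consist of the $j$-tuples that have a common $R$-neighbour. Then $R^{(2)}$ is full, and by (1) and induction every $R^{(j)}$ is full.

So some element is adjacent to every element. The set of such elements is a $G$-invariant subuniverse, and hence equals $K$. This contradicts $R\ne K^2$. ∎

The idempotent $n$-ary polymorphisms form a subuniverse of $A^{A^n}$. The group $G=S_n$ acts on it by permuting arguments. Let $K$ be a minimal nonempty $G$-invariant subuniverse of it.

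Call $F\subseteq K$ a *face* if
$$(g_1(\mathbf t_1),\dots,g_r(\mathbf t_r))\in R\tag{4}$$
for all $R\in\Gamma$, all $g_1,\dots,g_r\in F$, and all $\mathbf t_1,\dots,\mathbf t_r\in A^n$ that satisfy $R$ coordinatewise. Let $E_q$ consist of the $q$-tuples whose entries form a face. Each $E_q$ is a $G$-invariant subuniverse closed under permuting coordinates, and $E_2$ is reflexive.

**Lemma 11.** No connected component of $E_2$ is invariant under $G$.

*Proof.* The components are congruence classes, and hence subuniverses. An invariant component would equal $K$. Lemma 10 would then make $E_2$, and inductively every $E_q$, full. So $K$ would be a face.

Order $A$ linearly and put $h(\mathbf t)=\min_{g\in K}g(\mathbf t)$. By (4), $h$ would be a polymorphism. It would be symmetric because $K$ is $G$-invariant. This contradicts our assumption. ∎

We now construct a semidefinite programming (SDP) gap, extending the cyclic construction in [KŽ].

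**The instance.** A *block* is a copy of a pp-definition of $K$, with equalities eliminated by identification. Any solution of a block determines a table $g\in K$. A *link* between two tables consists of the constraints (4), which say that they form a face. Links use only relations of $\Gamma$.

Fix $N\ge3$ and a base block with table $g_0$. For each $\pi\in G$, add $N-1$ new blocks, and link consecutive members of the sequence
$$g_0,\;g_{\pi,1},\;\dots,\;g_{\pi,N-1},\;\pi^{-1}g_0.$$
The last table is the base table with its entries permuted.

A solution would make the component of $g_0$ invariant under $G$. By Lemma 11, the instance is unsatisfiable. It has $\Theta(N)$ constraints, so its normalized optimum is $\Omega(1/N)$.

**The SDP solution.** The basic SDP assigns a vector to each variable–value pair and a local distribution to each constraint. It also has a distinguished unit vector. Inner products must agree with the one- and two-variable marginals of the local distributions.

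Fix $g\in K$. For each $\tau\in G$, fix a solution $\alpha_\tau$ of a block whose table is $\tau g$. Let $(b_\tau)$ be the standard basis of $\mathbb C^G$. Choose Hermitian matrices $H_\pi$ with $\exp(\mathrm iH_\pi)b_\tau=b_{\pi\tau}$.

Give the $j$th block on the $\pi$-cycle the orthonormal basis $\exp(\mathrm ijH_\pi/N)b_\tau$, $\tau\in G$. At $j=N$, this is the base block's basis, relabelled exactly as the table $\pi^{-1}g_0$ requires.

Let $Q_{\beta,\tau}$ be the rank-one projections onto the basis vectors of block $\beta$. We work in the real space of Hermitian matrices, with inner product $\operatorname{Tr}(YY')/|G|$. The distinguished unit vector is the identity matrix. To a variable $y$ of block $\beta$ and a value $a$, assign
$$\sum_{\tau:\ \alpha_\tau(y)=a}Q_{\beta,\tau}.$$

For a constraint inside a block, use $\alpha_\tau$ with $\tau$ uniform. For a link between blocks $\beta$ and $\beta'$, choose labels $(\tau,\tau')$ with probability $\operatorname{Tr}(Q_{\beta,\tau}Q_{\beta',\tau'})/|G|$. These numbers are nonnegative and have uniform marginals. They reproduce all the required inner products.

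Block constraints always hold. Consecutive bases differ by $O(1/N)$, so the labels of a link fail to correspond with probability $O(1/N^2)$. When they correspond, the two tables are equal and the link holds. The normalized SDP cost is therefore $O(1/N^2)$.

**Conclusion.** Raghavendra's theorem [R] says the following under the UGC. If an instance has normalized basic SDP cost $a$ and optimum cost $b$, then for every $\zeta>0$ it is NP-hard to distinguish optimum at most $a+\zeta$ from optimum at least $b-\zeta$ for the same language. (We treat a constraint with repeated variables as a predicate of smaller arity, which is still a single constraint of $\Gamma$.)

Taking $\zeta=N^{-2}$ gives a hardness ratio of $\Omega(N)$. Since $N$ is arbitrary, Theorem 1(b) follows. ∎
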